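\documentclass[a4paper,12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title{Isometry groups of simply connected\\ pseudo-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we determine the signatures in which D'Ambra's compactness theorem holds. We prove that all compact simply connected real-analytic manifolds of signature $(p,q)$ have compact isometry group if and only if $\min(p,q)\leq 1$ or $p+q\leq 8$. We show that in any signature a non-compact isometry group contains a $3$-torus acting almost freely. We also study a null plane distribution associated with such a group and use it to characterize the manifolds on which it occurs for metrics of index two or three.
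\end{abstract}

\section{Introduction}

The isometry group of a compact Riemannian manifold is compact. For indefinite metrics this fails already on flat tori, and the question of how the failure is related to the topology of the manifold goes back to the work of M.~Gromov on rigid geometric structures \cite{Gr, DG}. The basic result in this direction is due to G.~D'Ambra \cite{DA}: a compact simply connected real-analytic Lorentzian manifold has compact isometry group. In the same paper she showed that some restriction on the signature is needed, by constructing an analytic metric of signature $(7,2)$ on $S^3\times S^3\times S^3$ with non-compact isometry group.

Later work has dealt mainly with Lorentzian or with homogeneous manifolds. A version of the theorem for smooth stationary Lorentzian metrics was obtained by P.~Piccione and A.~Zeghib \cite{PZ}, and its conformal analog by K.~Melnick and V.~Pecastaing \cite{MP}. O.~Baues, W.~Globke and A.~Zeghib \cite{BGZ} proved that a simply connected homogeneous space of finite volume has compact isometry group if the index $\min(p,q)$ is at most two, and gave non-compact examples of higher index. These results do not say in which signatures D'Ambra's theorem remains true, or whether dimension nine is the first one in which it fails. As far as we know, these questions have remained open.

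In this note we answer them. We prove that \emph{the isometry group is compact for every compact simply connected analytic manifold of signature $(p,q)$ exactly when $\min(p,q)\leq 1$ or $p+q\leq 8$} (Theorem~\ref{main}). Thus the Lorentzian hypothesis can be dropped in all dimensions up to eight, and in no higher dimension can it be replaced by another indefinite signature.

Our starting point, as in \cite{DA}, is Gromov's description of the orbits of maximal abelian groups of isometries. It shows that a non-compact isometry group gives a Killing field which is tangent to the orbits of a torus without belonging to its Lie algebra (Section 2). In Section 3 we associate with this field a nowhere vanishing skew-symmetric endomorphism of square zero, and deduce that a $3$-torus acts almost freely. When the endomorphism has rank two, its image is a distribution of null planes. In Section 4 we show that the orthogonal distribution defines a fibration over the $2$-sphere, whose fibres have dimension at least seven. The remaining possibility in low dimensions occurs only in signature $(4,4)$ and is excluded in Section 5. In Section 6 we extend D'Ambra's example to all signatures left. The same construction shows that the conditions of Section 4 are also sufficient, so we obtain a description of all compact simply connected manifolds carrying an analytic metric of index two or three with non-compact isometry group (Theorem~\ref{char}).

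\section{Killing fields tangent to torus orbits}

All manifolds in this paper are connected and without boundary, and ``analytic'' means real-analytic. Unless stated otherwise, $M$ is a compact simply connected analytic $n$-manifold and $g$ is an analytic metric on $M$ of signature $(p,q)$, with Levi-Civita connection $\nabla$. The {\bf index} of $g$ is $\min(p,q)$. It is the maximal dimension of a totally isotropic subspace of a tangent space. Recall that the Killing fields of $g$ are analytic, and that a Killing field or an isometry is determined by its $1$-jet at one point.

If ${\cal S}$ is a finite family of analytic tensor fields on $M$, we denote by $Aut(g,{\cal S})$ the Lie group of isometries preserving every member of ${\cal S}$. For empty ${\cal S}$ this is the isometry group $Iso(M,g)$. The pair $(g,{\cal S})$ is a rigid analytic structure of algebraic type, so the following theorem of Gromov applies to it (\cite[Section 3]{Gr}; see also \cite{DA, DG, Me}).

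\begin{thm}\label{gromov}
The group $Aut(g,{\cal S})$ and each of its isotropy subgroups have finitely many connected components. The orbits of $Aut(g,{\cal S})$ are embedded submanifolds of $M$.
\end{thm}

Let $T$ be a torus of isometries with Lie algebra $\ft$. We write $X_v$ for the Killing field generated by $v\in\ft$ and set $\ft_x=\{v\in\ft~|~X_v(x)=0\}$. The action is {\bf almost free} if $\ft_x=0$ for all $x$.

The next lemma is contained in \cite{Gr} and is also the first step in \cite{DA}. We recall how it follows from Theorem~\ref{gromov}.

\begin{lm}\label{field}
Suppose that $G=Aut(g,{\cal S})$ is not compact. Then there are a torus $T\subset G$ and a $T$-invariant Killing field $Y$, not of the form $X_v$, $v\in\ft$, which is tangent to the $T$-orbits at a dense set of points.
\end{lm}
{\it Proof:} By Theorem~\ref{gromov}, the identity component of $G$ is not compact, so it contains a closed subgroup isomorphic to $\R$. Let $A$ be a maximal connected abelian subgroup of $G$ containing this subgroup. Then $A$ is closed and non-compact, hence $A=T\times\R^m$, where $T$ is a torus and $m\geq 1$.

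The centralizer $Z$ of $A$ in $G$ is the group $Aut(g,{\cal S}')$, where ${\cal S}'$ is obtained by adding to ${\cal S}$ a basis of the Killing fields of $A$. By maximality, $A$ is the identity component of $Z$. Theorem~\ref{gromov} applied to $Z$ shows that each isotropy group $A_x$ has finitely many components and that the orbit map $A/A_x\to M$ is an embedding. In particular, the projection of $A_x$ to $\R^m$ is a vector subspace $V_x$.

Let $a_1,\dots,a_m$ be a basis of $\R^m$. These isometries preserve the finite volume of $M$, so almost every point $x$ is recurrent for each of them. If $a_i^{n_j}x\to x$ with $n_j\to\infty$, then $n_ja_i\to 0$ in $\R^m/V_x$, because the orbit is embedded. Hence $a_i\in V_x$. Thus for almost every $x$ we have $V_x=\R^m$, i.e. $Ax=Tx$. We take for $Y$ the Killing field of any non-zero element of $\R^m$. {\it q.e.d.}

\medskip

It is essential for us to control $Y$ along the singular orbits as well. The following is an infinitesimal form of a result of A.~Haefliger and \'E.~Salem \cite{HS}, and we give a direct proof.

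\begin{lm}\label{smooth}
The set $M_0=\{x\in M~|~\ft_x=0\}$ is open and dense, and there is a smooth $T$-invariant map $u:M\to\ft$ such that
\begin{equation}\label{Y}
Y(x)=X_{u(x)}(x),\qquad x\in M.
\end{equation}
\end{lm}
{\it Proof:} Fix $x\in M$, set $\fh=\ft_x$ and choose a decomposition $\ft=\fh\oplus\fm$. By the slice theorem, a neighbourhood of $x$ can be identified with a neighbourhood of the origin in $\fm\times\R^l\times\mathbb{C}^r$ in such a way that $\fm$ acts by translations of the first factor, while $v\in\fh$ acts by the linear field
$$
(0,\,0,\,i\chi_1(v)z_1,\dots,i\chi_r(v)z_r),\qquad \chi_j\in\fh^{\ast}.
$$
The weights $\chi_j$ span $\fh^{\ast}$, since a Killing field vanishing near $x$ is zero. Therefore every point with $z_1\cdots z_r\neq 0$ lies in $M_0$, and $M_0$ is dense. It is clearly open.

On $M_0$ the orbits form a distribution, and $Y$ is tangent to it by continuity. So (\ref{Y}) defines a unique smooth map $u$ on $M_0$. It is $T$-invariant because $Y$ is. Write $u=u_{\fh}+u_{\fm}$ near $x$. The function $u_{\fm}$ is the first component of $Y$, hence it extends smoothly. Set $z_j=\xi+i\eta$ and $dz_j(Y)=P+iQ$. On $M_0$ we have $P+iQ=i\chi_j(u_{\fh})z_j$, thus $\xi P+\eta Q=0$ on the whole neighbourhood. It follows that $P$ vanishes for $\eta=0$, so $P=-\eta a_j$ and $Q=\xi a_j$ for a smooth function $a_j$. This function extends $\chi_j(u_{\fh})$. Since the weights span $\fh^{\ast}$, the map $u_{\fh}$ extends smoothly too.

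The local extensions agree because $M_0$ is dense. Identity (\ref{Y}) and the invariance of $u$ hold everywhere by continuity. {\it q.e.d.}

\section{Almost free actions}

In this section we assume that $G=Aut(g,{\cal S})$ is not compact and keep the notation $T$, $Y$, $u$ introduced above. Define an endomorphism $N$ of $TM$ by
\begin{equation}\label{N}
N\xi=X_{du(\xi)}(x),\qquad \xi\in T_xM.
\end{equation}
Its image is tangent to the orbits. Moreover $rank\,N_x\leq rank\,du_x$, with equality on $M_0$.

\begin{lm}\label{nilp}
At every point $N$ is skew-symmetric, $N^2=0$ and $N\neq 0$. Hence its image is totally isotropic, its rank is even, and
\begin{equation}\label{rank}
2\leq rank\,N_x\leq\min(p,q),\qquad x\in M.
\end{equation}
\end{lm}
{\it Proof:} Fix $x$ and set $v=u(x)$. Let $v_1,\dots,v_k$ be a basis of $\ft$ and write $u=\sum u_iv_i$. By (\ref{Y}), the Killing field $K=Y-X_v$ is equal to $\sum (u_i-u_i(x))X_{v_i}$. Therefore
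$$
K(x)=0,\qquad (\nabla K)_x=N_x.
$$
This shows that $N_x$ is skew-symmetric, so its rank is even. If $N_x=0$, then $K=0$ on $M$, i.e. $Y=X_v$, contrary to Lemma~\ref{field}. Since $u$ is $T$-invariant, $du$ vanishes on the vectors tangent to the orbits, and $N^2=0$. Finally, $g(N\xi,N\eta)=-g(\xi,N^2\eta)=0$. {\it q.e.d.}

\medskip

Note that (\ref{rank}) is impossible when the index is $0$ or $1$. This recovers D'Ambra's theorem. For arbitrary signature we have the following:

\begin{thm}\label{torus}
If $G=Aut(g,{\cal S})$ is not compact, then every orbit of $T$ has dimension at least three, and a $3$-dimensional subtorus of $T$ acts almost freely on $M$.
\end{thm}
{\it Proof:} By (\ref{rank}), all orbits have dimension at least two. Suppose that the orbit of a point $x$ has dimension two. Let $H$ be the subtorus with Lie algebra $\fh=\ft_x$, and let $F$ be the component of its fixed point set containing $x$. Then $F$ is a compact submanifold without boundary. For $y\in F$ we have $\ft_y\supset\fh$ and $codim\,\ft_y\geq 2$, so $\ft_y=\fh$.

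Let $\overline{u}:M\to\ft/\fh\cong\R^2$ be the map induced by $u$. For $y\in F$, identity (\ref{N}) gives $rank\,d\overline{u}_y=rank\,N_y=2$. The space $T_yM$ is the direct sum of $T_yF$ and of non-trivial irreducible representations of $H$. The linear map $d\overline{u}_y$ is $H$-invariant, so it vanishes on the latter summands. Thus $\overline{u}|F$ is a submersion of the compact manifold $F$ into $\R^2$. This is impossible at a maximum point of one of its coordinates.

So all the subspaces $\ft_x$ have codimension at least three. There are finitely many of them since $M$ is compact. The $3$-dimensional subspaces of $\ft$ which meet each $\ft_x$ trivially form a non-empty open subset of the Grassmannian. This subset contains a rational subspace, which is the Lie algebra of the required subtorus. {\it q.e.d.}

\begin{cor}
The group $Iso(M,g)$ is compact, whatever the signature, if $\chi(M)\neq 0$ or if the sum of the Betti numbers of $M$ is less than eight.
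\end{cor}
{\it Proof:} An almost free action of $T^3$ gives a nowhere vanishing vector field, so $\chi(M)=0$. It also forces $dim\,H^{\ast}(M,\mathbb{Q})\geq 8$, by the toral rank inequality for tori of dimension at most three \cite[Chapter 4]{AP}. {\it q.e.d.}

\begin{cor}
The group of holomorphic isometries of a compact simply connected analytic pseudo-K\"ahler manifold is compact.
\end{cor}
{\it Proof:} Let ${\cal S}$ consist of the K\"ahler form. Since $b_1(M)=0$, every vector field preserving this form is Hamiltonian and therefore has a zero. So no circle in $Aut(g,{\cal S})$ acts almost freely. {\it q.e.d.}

\section{Null planes and fibrations over the sphere}

From now on ${\cal S}$ is empty. In this section we consider the case when $N$ has rank two at every point, so that $Im\,N$ is a distribution of null planes. By Lemma~\ref{nilp}, this is always so if the index of $g$ is two or three.

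\begin{prop}\label{fibration}
If $N$ has rank two at every point, then $Ker\,N=(Im\,N)^{\perp}$ is the vertical distribution of a $T$-invariant submersion $\nu:M\to S^2$.
\end{prop}
{\it Proof:} The rank of $du$ is two on the dense set $M_0$, hence at most two on $M$. On the other hand it is not less than the rank of $N$. Thus $u$ has constant rank two and $Ker\,du=Ker\,N$. This distribution is integrable. Its leaves are the connected components of the level sets of $u$, so they are compact and $T$-invariant.

Let $L$ be a leaf. By the constant rank theorem, the plane $du(T_xM)\subset\ft$ does not depend on $x\in L$. Choose a linear map $\ell:\ft\to\R^2$ which is injective on this plane. Then $\ell\circ u$ is a submersion near $L$, with the same vertical distribution as $u$. Since $L$ is compact, it has a neighbourhood diffeomorphic to $L\times D^2$ on which $\ell\circ u$ is the second projection, and the slices $L\times\{pt\}$ are leaves.

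It follows that the space of leaves is a compact surface $\Sigma$ and that $M\to\Sigma$ is a fibre bundle with connected fibres. Then $\pi_1(M)\to\pi_1(\Sigma)$ is surjective, so $\Sigma=S^2$. {\it q.e.d.}

\medskip

To estimate the dimension of the fibres we shall need the following:

\begin{lm}\label{betti}
Let $L$ be a compact orientable manifold with an almost free action of $T^3$. If $dim\,L\leq 6$, then $b_1(L)\geq 2$.
\end{lm}
{\it Proof:} The quotient $B=L/T^3$ is a compact orientable orbifold of dimension $dim\,L-3\leq 3$. Its real cohomology satisfies Poincar\'e duality \cite{Sa}. Hence $b_2(B)$ is equal to $0$ if $dim\,B\leq 1$, to $1$ if $dim\,B=2$, and to $b_1(B)$ if $dim\,B=3$. In all cases
\begin{equation}\label{b2}
b_2(B)\leq b_1(B)+1.
\end{equation}
The isotropy groups are finite, so the Borel construction $L\times_{T^3}ET^3$ has the real cohomology of $B$. The principal $T^3$-bundle $L\times ET^3$ over it gives the exact sequence
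$$
0\to H^1(B,\R)\to H^1(L,\R)\to H^1(T^3,\R)\to H^2(B,\R).
$$
Therefore $b_1(L)\geq b_1(B)+3-b_2(B)$, and the lemma follows from (\ref{b2}). {\it q.e.d.}

\begin{prop}\label{nine}
If a compact simply connected $n$-manifold $M$ admits an almost free action of $T^3$ and an invariant submersion $\nu:M\to S^2$, then $n\geq 9$.
\end{prop}
{\it Proof:} The map $\nu$ is a fibre bundle. The exact sequence
$$
\Z=\pi_2(S^2)\to\pi_1(L)\to\pi_1(M)=1
$$
shows that its fibre $L$, which is connected because $S^2$ is simply connected, has cyclic fundamental group. Thus $b_1(L)\leq 1$. Moreover $L$ is orientable, as it has trivial normal bundle in $M$, and $T^3$ acts almost freely on it. Lemma~\ref{betti} gives $n-2=dim\,L\geq 7$. {\it q.e.d.}

\section{Dimension at most eight}

We can now prove the compactness part of our main result.

\begin{thm}\label{eight}
A compact simply connected analytic pseudo-Riemannian manifold of dimension at most eight has compact isometry group.
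\end{thm}
{\it Proof:} Suppose that $n\leq 8$ and that $Iso(M,g)$ is not compact. If $N$ had rank two at every point, Theorem~\ref{torus} and Propositions~\ref{fibration} and \ref{nine} would give $n\geq 9$. Hence, by Lemma~\ref{nilp}, $rank\,N\geq 4$ on a non-empty open set $U$, and (\ref{rank}) shows that the signature is $(4,4)$.

For $x\in U\cap M_0$ we have
$$
Im\,N_x\subset T_x(Tx)\subset Ker\,N_x .
$$
The first space has dimension at least four and the last one at most four. So the three spaces coincide. Thus $dim\,T=4$ and the orbits in $U\cap M_0$ are totally isotropic. By analyticity,
\begin{equation}\label{null}
g(X_v,X_w)=0\quad\mbox{on }M\mbox{ for all }v,w\in\ft .
\end{equation}

We claim that $T$ acts freely. Let $v\in\ft_x$ and set $C=(\nabla X_v)_x$. The second-order term of the identity $g(X_v,X_v)=0$ at $x$ gives $g(C\xi,C\xi)=0$ for all $\xi\in T_xM$. Since $C$ is skew-symmetric, this means that $C^2=0$. But $C$ is semisimple, because it belongs to the Lie algebra of the linear isotropy group of $T$ at $x$, which is compact. Hence $C=0$, so $X_v=0$ and $v=0$. Thus the action is almost free.

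Take a basis $v_1,\dots,v_4$ of $\ft$ and set $e_i=g(X_{v_i},\cdot)$. These $1$-forms are $T$-invariant and linearly independent at every point. By (\ref{null}) they vanish on the orbits, so they form a basis of the dual of $T_xM/T_x(Tx)$. If $a\in T$ fixes $x$, then $da_x$ acts trivially on $T_x(Tx)$ and on $T_xM/T_x(Tx)$. Since it has finite order, it is the identity. Therefore $a=1$, and the claim is proved.

It follows that $B=M/T$ is a compact $4$-manifold and that $e_1,\dots,e_4$ descend to a coframe on $B$. In particular $\chi(B)=0$. On the other hand $B$ is simply connected, since $M$ is and the fibres of $M\to B$ are connected. Then $\chi(B)=2+b_2(B)>0$, a contradiction. {\it q.e.d.}

\medskip

\noindent{\bf Remark 1.} The theorem holds also if $\pi_1(M)$ is finite. Indeed, $Iso(M,g)$ is then a quotient of a closed subgroup of the isometry group of the compact universal cover.

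\medskip

\noindent{\bf Remark 2.} Analyticity is used in Theorem~\ref{gromov} and in the proof of (\ref{null}). We make no claim about metrics which are only smooth.

\section{Non-compact isometry groups via shears of torus orbits}

The idea of translating the orbits of a $3$-torus by amounts depending on the orbit comes from the example in \cite{DA}. Here we put it in a form which applies to all the manifolds of Section 4 and gives control of the signature.

Let $M$ be a compact smooth $n$-manifold with an almost free action of $T=T^3$ and an invariant submersion $\nu:M\to S^2$. Denote by ${\cal V}$ the distribution tangent to the orbits. Then ${\cal V}\subset Ker\,d\nu$, and $Ker\,d\nu/{\cal V}$ is an equivariant vector bundle of rank $n-5$.

\begin{prop}\label{shear}
Suppose that $Ker\,d\nu/{\cal V}$ has an invariant metric of signature $(r,s)$. Then, for a suitable compatible analytic structure, $M$ admits analytic metrics of signatures $(r+3,s+2)$ and $(r+2,s+3)$ with non-compact isometry groups.
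\end{prop}
{\it Proof:} Choose an analytic structure on $M$ for which the action is analytic \cite{Il}. Smooth functions and tensor fields on $M$ can be $C^1$-approximated by analytic ones \cite{Gra}, and averaging over $T$ preserves analyticity. Hence there is an invariant analytic Riemannian metric $g_0$. Regard $S^2$ as the unit sphere in $\ft=\R^3$. Approximating $\nu$, averaging and normalizing, we may assume that $\nu$ is analytic. This replaces $Ker\,d\nu/{\cal V}$ by an equivariantly isomorphic bundle.

Consider the $g_0$-orthogonal decomposition
$$
TM={\cal V}\oplus{\cal W}\oplus{\cal H},\qquad Ker\,d\nu={\cal V}\oplus{\cal W}.
$$
By the same approximation argument, ${\cal W}$ has an invariant analytic metric $h$ of signature $(r,s)$. We extend $h$ by zero on ${\cal V}\oplus{\cal H}$. Let $\theta$ be the $\R^3$-valued $1$-form which vanishes on ${\cal W}\oplus{\cal H}$ and satisfies $\theta(X_v)=v$. For $\varepsilon=\pm 1$ define an invariant analytic symmetric tensor $g$ by
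\begin{equation}\label{metric}
g(\xi,\xi)=\varepsilon\langle\nu,\theta(\xi)\rangle^2+2\langle\nu\times d\nu(\xi),\theta(\xi)\rangle+h(\xi,\xi),
\end{equation}
where $\langle\,,\rangle$ and $\times$ are the scalar and the vector product of $\R^3$.

At each point, $(\theta,d\nu)$ maps ${\cal V}\oplus{\cal H}$ isomorphically onto $\R\nu\oplus\nu^{\perp}\oplus\nu^{\perp}$. The first term of (\ref{metric}) has sign $\varepsilon$ on $\R\nu$. The second one is a non-degenerate pairing between the two copies of $\nu^{\perp}$, so it has signature $(2,2)$. Thus $g$ has signature $(r+3,s+2)$ for $\varepsilon=1$ and $(r+2,s+3)$ for $\varepsilon=-1$.

Now set $\varphi_t(x)=\exp(t\nu(x))\cdot x$. This is a one-parameter group of diffeomorphisms, since $\nu$ is invariant. If $\xi\in T_xM$ and $a=\exp(t\nu(x))$, then
\begin{equation}\label{dphi}
d\varphi_t(\xi)=da\big(\xi+tX_{d\nu(\xi)}(x)\big).
\end{equation}
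Therefore
$$
\varphi_t^{\ast}\nu=\nu,\qquad \varphi_t^{\ast}h=h,\qquad \varphi_t^{\ast}\theta=\theta+t\,d\nu .
$$
The identities $\langle\nu,d\nu(\xi)\rangle=0$ and $\langle\nu\times d\nu(\xi),d\nu(\xi)\rangle=0$ now show that $\varphi_t^{\ast}g=g$.

Finally, if $d\nu(\xi)\neq 0$, then by (\ref{dphi}) the $g_0$-length of $d\varphi_t(\xi)$ tends to infinity with $t$. So the isometries $\varphi_t$ are not contained in a compact subgroup of $Iso(M,g)$. {\it q.e.d.}

\medskip

\noindent{\bf Example 1.} Let $M=S^3\times S^3\times S^3$, with $T^3$ acting by the three Hopf actions, and let $\nu$ be the Hopf map of the first factor. Then $Ker\,d\nu/{\cal V}$ is the pull-back of the tangent bundle of $S^2\times S^2$. The sum and the difference of the round metrics have signatures $(4,0)$ and $(2,2)$. So we obtain metrics with non-compact isometry group in the signatures $(7,2)$, $(6,3)$ and $(5,4)$. The first of these cases is the one found in \cite{DA}.

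\medskip

\noindent{\bf Example 2.} Let $B$ be a K3 surface. Its intersection form contains a hyperbolic plane, so there is a complex line bundle $E$ with $c_1(E)^2=-24$. The bundles $E\oplus E^{-1}$ and $T^{1,0}B$ have the same Chern classes, hence they are isomorphic as smooth complex bundles. Thus $B$ has metrics of signatures $(4,0)$ and $(2,2)$.

Let $P\to B$ be a principal $T^3$-bundle whose three Chern classes are part of a basis of $H^2(B,\Z)$. The map $\pi_2(B)\to\pi_1(T^3)$ is onto, so $P$ is simply connected. Set $M=S^3\times P$. Let $S^1\times T^2$ act on $M$ by the Hopf action on $S^3$ and through the first two circle factors of the structure group on $P$. Let $\nu$ be the Hopf map of $S^3$. Then $Ker\,d\nu/{\cal V}$ is equivariantly the sum of a trivial line bundle and the pull-back of $TB$. It has invariant metrics of signatures $(5,0)$, $(4,1)$ and $(3,2)$. Proposition~\ref{shear} gives metrics with non-compact isometry group in the signatures $(8,2)$, $(7,3)$, $(6,4)$ and $(5,5)$.

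\medskip

These examples complete the proof of our main result.

\begin{thm}\label{main}
Let $p,q\geq 0$. Every compact simply connected analytic pseudo-Riemannian manifold of signature $(p,q)$ has compact isometry group if and only if $\min(p,q)\leq 1$ or $p+q\leq 8$.
\end{thm}
{\it Proof:} For $\min(p,q)\leq 1$ compactness is D'Ambra's theorem (or Lemma~\ref{nilp}), and for $p+q\leq 8$ it is Theorem~\ref{eight}.

Let $p,q\geq 2$ and $p+q\geq 9$. We construct a manifold with non-compact isometry group by induction on $p+q$. Changing the sign of the metric, we may assume that $p\geq q$. Examples 1 and 2 cover all cases with $p+q=9$ or $10$. If $p+q\geq 11$, then $p\geq 6$, so there is an example of signature $(p-2,q)$. Its product with the round $2$-sphere has signature $(p,q)$ and its isometry group is again non-compact. {\it q.e.d.}

\medskip

For index two and three we can also say which manifolds occur.

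\begin{thm}\label{char}
For a compact simply connected smooth manifold $M$ the following conditions are equivalent:

\smallskip

$(i)$ for some compatible analytic structure, $M$ admits an analytic metric of index two with non-compact isometry group;

\smallskip

$(ii)$ the same holds with index three;

\smallskip

$(iii)$ $M$ admits an almost free action of $T^3$ and an invariant submersion onto $S^2$.
\end{thm}
{\it Proof:} Under $(i)$ or $(ii)$, Lemma~\ref{nilp} shows that $N$ has rank two at every point. Then $(iii)$ follows from Theorem~\ref{torus} and Proposition~\ref{fibration}.

Conversely, assume $(iii)$. Then $n\geq 9$ by Proposition~\ref{nine}. The bundle $Ker\,d\nu/{\cal V}$ has an invariant positive definite metric, so Proposition~\ref{shear} yields metrics of signatures $(n-2,2)$ and $(n-3,3)$. {\it q.e.d.}

\begin{cor}
If $M$ is compact and simply connected and $b_2(M)=b_3(M)=0$, then every analytic metric of index at most three on $M$ has compact isometry group.
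\end{cor}
{\it Proof:} Otherwise there is a fibre bundle $\nu:M\to S^2$ with fibre $L$. The group $H^2(M,\Z)$ is torsion-free, hence zero, so $\nu$ lifts to a map $M\to S^3$. The homotopy fibre $\widetilde{L}$ of this lift is connected and is homotopy equivalent to a covering space of $L$. In its Wang sequence
$$
H^2(\widetilde{L},\R)\stackrel{D}{\longrightarrow}H^0(\widetilde{L},\R)\longrightarrow H^3(M,\R)=0
$$
there is a class $a$ with $Da=1$. Since $D$ is a derivation, $D(a^k)=ka^{k-1}$. So $a^k\neq 0$ for all $k$, which is impossible on a finite-dimensional manifold. {\it q.e.d.}

\medskip

The corollary applies, for instance, to $S^5\times S^5\times S^5$, which has a free action of $T^3$. Hence the submersion cannot be omitted from condition $(iii)$ of Theorem~\ref{char}.

\begin{thebibliography}{99}

\bibitem{AP} C. Allday, V. Puppe, {\it Cohomological methods in transformation groups}, Cambridge Stud. Adv. Math. 32, Cambridge Univ. Press, 1993.

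\bibitem{BGZ} O. Baues, W. Globke, A. Zeghib, Simply connected indefinite homogeneous spaces of finite volume, arXiv preprint, 2018.

\bibitem{DA} G. D'Ambra, Isometry groups of Lorentz manifolds, {\it Invent. Math.} {\bf 92} (1988), 555--565.

\bibitem{DG} G. D'Ambra, M. Gromov, Lectures on transformation groups: geometry and dynamics, {\it Surveys in Differential Geometry} {\bf 1} (1991), 19--111.

\bibitem{Gra} H. Grauert, On Levi's problem and the imbedding of real-analytic manifolds, {\it Ann. of Math.} {\bf 68} (1958), 460--472.

\bibitem{Gr} M. Gromov, Rigid transformations groups, in {\it G\'eom\'etrie diff\'erentielle (Paris, 1986)}, Travaux en Cours 33, Hermann, Paris, 1988, 65--139.

\bibitem{HS} A. Haefliger, \'E. Salem, Actions of tori on orbifolds, {\it Ann. Global Anal. Geom.} {\bf 9} (1991), 37--59.

\bibitem{Il} S. Illman, Every proper smooth action of a Lie group is equivalent to a real analytic action: a contribution to Hilbert's fifth problem, in {\it Prospects in topology}, Ann. of Math. Stud. 138, Princeton Univ. Press, 1995, 189--220.

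\bibitem{Me} K. Melnick, A Frobenius theorem for Cartan geometries, with applications, {\it Enseign. Math.} {\bf 57} (2011), 57--89.

\bibitem{MP} K. Melnick, V. Pecastaing, The conformal group of a compact simply connected Lorentzian manifold, {\it J. Amer. Math. Soc.} {\bf 35} (2022), 81--122.

\bibitem{PZ} P. Piccione, A. Zeghib, Actions of discrete groups on stationary Lorentz manifolds, {\it Ergodic Theory Dynam. Systems} {\bf 34} (2014), 1640--1673.

\bibitem{Sa} I. Satake, On a generalization of the notion of manifold, {\it Proc. Nat. Acad. Sci. U.S.A.} {\bf 42} (1956), 359--363.

\end{thebibliography}

\end{document}
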